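# Sample-optimal Hamiltonian learning on all bounded-degree graphs at every temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** At every fixed temperature, $O(\log(n/\delta)/\varepsilon^2)$ copies of a quantum Gibbs state suffice to learn a bounded-degree local Hamiltonian on $n$ qubits in polynomial time. The interaction graph may be arbitrary and unknown. The bound is optimal in $n$, $\varepsilon$ and $\delta$. Near-optimal bounds for noncommuting Hamiltonians were previously known only at high temperature or on lattices. The proof develops a quantum version of the spin-flipping argument of Santhanam and Wainwright.

## 1. The problem and the results

Write an operator on $n\ge2$ qubits in the Pauli basis as $X=\sum_P X[P]\,P$, and put $|X|=\max_P|X[P]|$. The *terms* of $X$ are the Paulis with $X[P]\neq0$. Its *graph* joins two qubits when some term acts on both.

Fix $k$ and $d$. Let $\mathcal H$ be the set of traceless Hermitian $H$ such that $|H|\le1$, each term acts on at most $k$ qubits, and at most $d$ terms act on each qubit.

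We receive copies of $\rho_H=e^{-\beta H}/\operatorname{tr}e^{-\beta H}$, where $\beta>0$ is known and $H\in\mathcal H$. We must output $\hat H$ with $|\hat H-H|\le\varepsilon$, with probability at least $1-\delta$. There are two versions.

- In *parameter learning* we get a list of Paulis that contains the terms of $H$ and obeys the same bounds $k,d$.
- In *structure learning* we get no list.

### Previous results

Anshu, Arunachalam, Kuwahara and Soleimanifar [AAKS] gave the first polynomial sample bound. Put
$$N_0=\frac{\log(n/\delta)}{\beta^2\varepsilon^2}.$$

- **Lower bound.** Haah, Kothari and Tang [HKT] showed that $\Omega(e^\beta N_0)$ copies are necessary, already for 2-local parameter learning.
- **High temperature.** $O(N_0)$ copies suffice for parameter learning [HKT]. Lewis, Tang and Wright [LTW] extended this to structure learning.
- **Lattices, all temperatures.** Chen, Anshu and Nguyen [CAN] used $e^{\operatorname{poly}(\beta)}N_0\operatorname{polylog}(1/\varepsilon)$ copies. Yang [Y] improved the prefactor to $e^{O(\beta)}$. Bergamaschi [B] extended the bound of [CAN] to unknown lattices.
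- **Known bounded-degree graphs, all temperatures.** Bakshi, Liu, Moitra and Tang [BLMT], as improved by Narayanan [N], used $\operatorname{poly}(n,\varepsilon^{-O(\beta^2)})$ copies. The bound in [CAN] is $\log(n/\delta)\cdot2^{2^{O(\beta^4)}\operatorname{poly}(1/\beta\varepsilon)}$.

So on general graphs the known bounds were polynomial in $n$ or exponential in $1/\varepsilon$. Near-optimal learning on such graphs, and structure learning from a degree bound alone, are both posed as open problems in [CAN].

### New results

Constants $C$ depend only on $k$, $d$ and any subscripts. They may change from line to line.

**Theorem 1.** Let $\beta>0$ and $\varepsilon,\delta\in(0,\frac12)$.

(a) Parameter learning is possible with $Ce^{C\beta^2}N_0$ copies. For fixed $\beta$ the running time is $n\,\varepsilon^{-2-o(1)}\operatorname{polylog}(n/\delta)$.

(b) Structure learning is possible with $\exp(Ce^{C\beta^2})N_0$ copies, measured one at a time. For fixed $\beta$ the running time is polynomial in $n$, $1/\varepsilon$ and $\log(1/\delta)$.

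(c) With no bound on time, structure learning is also possible with $Ce^{C\beta^2}N_0\log n$ copies.

On success, every term of $\hat H$ is a term of $H$. Hence the graph is recovered exactly if all nonzero coefficients exceed $\varepsilon$ in absolute value.

With [HKT], this shows that both problems have sample complexity $\Theta(\log(n/\delta)/\varepsilon^2)$ at every fixed temperature. Even on lattices it removes the factor $\operatorname{polylog}(1/\varepsilon)$.

The same analysis shows that a Hamiltonian is a Lipschitz function of the marginals of its Gibbs state, uniformly in $n$.

**Theorem 2.** For $\beta\ge1$, $p\ge1$ and $H,G\in\mathcal H$, possibly with different graphs,
$$|H-G|\le e^{C_p\beta^2}\max_{\emptyset\ne S\subseteq[n]}|S|^{-p}\,\big\|\operatorname{tr}_{S^c}(\rho_H-\rho_G)\big\|_1 .$$

We do not settle the dependence on $\beta$. Our exponent is $\beta^2$, while the lower bound has $\beta$, and on lattices [Y] and [B] have better $\beta$-dependence than (a) and (b) respectively. The constant in the running time of (a) is doubly exponential in $\beta^2$, and the degree of the polynomial in (b) is $Ce^{C\beta^2}$.

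### The method

Santhanam and Wainwright [SW] separate two Ising models as follows. Flipping spins near a disputed edge exposes its coefficient, whatever the rest of the graph does. Each flip changes probabilities by a bounded factor. So some local statistic must differ, and a decoder that matches local statistics needs only $O(\log n)$ samples. Lemma 4 is our version of their flipping lemma, and Theorem 2 is our version of their separation lemma.

In a quantum system the effect of a flip spreads. The tests used on lattices have tails $e^{-cr/\beta}$ at distance $r$. For large $\beta$ these tails are not summable on an expander.

Our new step is an amplification. Let $G=H+\gamma V$ be a candidate with tiny $\gamma$. The condition that $G$ leaves $\rho_H$ stationary is exactly linear in $G$. We may therefore divide by $\gamma$ and exponentiate the *normalized* error $V$. The resulting unitary nearly preserves $\rho_H$ locally, and we show that this forces $[V,H]\approx0$. The argument uses a radius independent of $\gamma$. Once $V$ nearly commutes with $H$, a test with superexponentially small tails detects $V$ at first order.

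Several ingredients are borrowed. Linear stationarity constraints appear in [BAL]. Proving approximate commutation first is the strategy of [BLMT], where the argument is global. Filtered Kubo–Martin–Schwinger (KMS) tests and accuracy halving come from [CAN]. Keeping the estimated terms inside the true ones comes from [B]. Section 4 is a quantitative form of Takesaki's uniqueness theorem for KMS dynamics [T].

## 2. Preliminaries

If $\beta<1$, replace $(H,\beta,\varepsilon)$ by $(\beta H,1,\beta\varepsilon)$. So assume $\beta\ge1$.

Write $\rho=\rho_H$, $\langle X\rangle=\operatorname{tr}\rho X$ and $X_G(z)=e^{izG}Xe^{-izG}$. Let $\Sigma=\{-\beta\le\operatorname{Im}z\le0\}$. Cyclicity of the trace and Hölder's inequality give
$$\langle[H,X]\rangle=0,\qquad \langle X_H(t-i\beta)Y\rangle=\langle YX_H(t)\rangle,\qquad |\langle X_H(z)Y\rangle|\le\|X\|\|Y\|\quad(z\in\Sigma).\tag{1}$$

### Locality

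Let $\Gamma$ be a graph on the qubits, of degree at most $2dk$, with a root $x$. The ball $B_r=B_r(x)$ has at most $e^{\kappa r}$ vertices, where $\kappa=\log(1+2dk)$. The letter $A$ always denotes one of the three single-qubit Paulis at $x$.

A Hamiltonian $G$ is *tame* if $|G|\le2$ and its terms have weight at most $k$ and are supported on cliques of $\Gamma$. Let $G^S$ be the part of $G$ whose terms are supported in $S$. Define
$$|Y|_x=\max_Pe^{-\operatorname{dist}(x,\operatorname{supp}P)}|Y[P]|,$$
$$N_a(X)=\inf\Big\{\sum_{r\ge0}e^{ar}\|X_r\|:\ X=\sum_rX_r,\ \operatorname{supp}X_r\subseteq B_r\Big\}.$$
For $a\ge0$, the norm $N_a$ is submultiplicative and dominates the operator norm.

We use the Lieb–Robinson bound [HHKL] in the following form. There is a constant $v$ such that, for tame $G$, real $t$ and $X$ supported in $B_r$,
$$\|X_G(t)-X_{G^{B_{r+j}}}(t)\|\le C|B_r|\,\|X\|\,\frac{(v|t|)^{j+1}}{(j+1)!}.\tag{2}$$
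We also use Duhamel's formula
$$X_G(t)-X_{G'}(t)=i\int_0^t\big([G-G',X_{G'}(u)]\big)_G(t-u)\,du.\tag{3}$$

**Lemma 3.** Let $G,G'$ be tame, let $t$ be real, and let the terms of $Y$ have diameter at most 2. For every $a\ge0$ there is $a'=a'(a,k,d)$ such that:

(i) $N_a([Y,X])\le C_a|Y|_xN_{a'}(X)$.

(ii) $N_a(X_G(t))\le e^{C_a(1+|t|)}N_{a'}(X)$.

(iii) $N_a(X_G(t)-X_{G'}(t))\le e^{C_a(1+|t|)}|G-G'|_xN_{a'}(X)$.

In addition, there is a constant $\tau_0\in(0,\frac12]$ such that:

(iv) $\|X_G(z)\|\le C\|X\|$ whenever $X$ is supported in $B_3$ and $|\operatorname{Im}z|\le\tau_0$.

*Proof.* For (i) and (ii) it suffices to treat $X$ supported in $B_r$. At most $Ce^{\kappa r}$ terms of $Y$ meet $B_r$. Each has coefficient at most $e^r|Y|_x$ and lies in $B_{r+2}$. This gives (i).

Telescoping (2) over $j$ gives $N_a(X_G(t))\le Ce^{(a+\kappa)r}\exp(e^av|t|)\|X\|$, which proves (ii). Part (iii) follows from (3), (i) and (ii).

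For (iv), the $j$-fold commutator of $G$ with $X$ has norm at most $C^jj!\|X\|$, because each new term must meet the support built so far. Sum the Taylor series in $\operatorname{Im}z$. The real part of $z$ acts by a unitary conjugation. ∎

If $S\supseteq B_R$ and $F$ is tame, then $|F-F^S|_x\le Ce^{-R}$. Repeated use of Lemma 3 therefore gives the following.

**Truncation principle.** Build an operator from Paulis on $B_2$ by a bounded number of products, commutators with tame Hamiltonians, and tame evolutions for times in $[-T,T]$, where $T\ge1$. Its $N_a$-norm is at most $e^{C_aT}$. Restricting all the Hamiltonians to a set $S\supseteq B_R$ changes it by at most $e^{C_aT-R}$ in that norm.

### Filters

Let $L\ge\beta$ be a parameter. Constants do not depend on $L$ until it is fixed in Proposition 9. Put
$$g(z)=\frac{e^{-z^2/4\beta}}{\sqrt{4\pi\beta}},\qquad f(z)=e^{-z^2}\,\frac{\sin(Lz/\tau_0)}{\pi z}.$$
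For real $u$, $|y|\le\beta$ and $c\ge0$,
$$\int|g(u+iy)|e^{c|u|}du\le e^{C_c\beta},\qquad |f(u+iy)|\le e^{C\beta L-u^2},\qquad\int|f(u)|\,du\le CL.\tag{4}$$

For $\phi\in\{f,g\}$ define $X^\phi_G(z)=\int\phi(u-z)X_G(u)\,du$. This equals $e^{izG}X_G^\phi(0)e^{-izG}$, since both sides are entire and agree for real $z$. By (1) for $G$, the *KMS test*
$$Z_G^\phi(A,O,t)=A^\phi_G(t-i\beta)\,O-O\,A_G^\phi(t)\tag{5}$$
has mean zero in $\rho_G$ for every operator $O$.

For tame $G$ and $X$ supported in $B_3$,
$$\|X^f_G(0)-X\|\le Ce^{-L}\|X\|.\tag{6}$$
To see this, shift the contour to $\operatorname{Im}z=-\tau_0$ and split the sine into two exponentials. Move the part containing $e^{iLz/\tau_0}$ to $\operatorname{Im}z=\tau_0$. The residue at $0$ contributes $X$. Both remaining integrals have norm at most $Ce^{-L}\|X\|$, by Lemma 3(iv).

In Sections 3–5, $H$ is tame for $\Gamma$.

## 3. A quantum flipping lemma

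Related local faithfulness estimates appear in [CAN] and, with a linear exponent, in [Y].

**Lemma 4.** Let $Y$ be Hermitian with terms of diameter at most 2, and let $Q$ be a term of $Y$ acting on $x$. There is an $A$ such that $X=i[Y,A]$ satisfies
$$\max_O|\langle OX\rangle|\ge e^{-C\beta}|Y[Q]|,\qquad \max_O|\langle OX_H^g(0)\rangle|\ge e^{-C\beta}|Y[Q]|,$$
where $O$ ranges over the terms of $X$.

*Proof.* Take $A$ anticommuting with $Q$. Then $X$ is Hermitian, is supported in $B_2$, and has $\|X\|\ge2|Y[Q]|$.

Averaging over all flips, that is, over all Paulis $F$ on $B_2$, isolates any coefficient:
$$X[O]\cdot I=\mathbb E_F\,FOXF .$$
Let $q=\beta/\tau_0\ge2$. By Lemma 3(iv), $\|\rho^{\pm1/2q}F\rho^{\mp1/2q}\|\le C$ for every Pauli $F$ on $B_2$. Multiply the identity on both sides by $\rho^{1/2q}$ and take Schatten $q$-norms. Since $\|\rho^{1/q}\|_q=1$, we get $|X[O]|\le C\|\rho^{1/2q}X\rho^{1/2q}\|_q$. Summing over $O$ gives the first inequality in
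$$\|X\|\le C\|\rho^{1/2q}X\rho^{1/2q}\|_q\le C\|X\|^{1-2/q}\|\rho^{1/4}X\rho^{1/4}\|_2^{2/q}.$$
The second is the three-lines theorem for Schatten norms, applied to $z\mapsto\rho^{z/4}X\rho^{z/4}$ with exponents $\infty$ and $2$ on the lines $\operatorname{Re}z=0$ and $1$.

Let $E_i$ be the eigenvalues of $H$ and $p_i$ their Gibbs weights. In an eigenbasis, we have shown that
$$\sum_{i,j}\sqrt{p_ip_j}\,|X_{ij}|^2\ge e^{-C\beta}\|X\|^2 .$$
Pairs with $|E_i-E_j|>\omega$ contribute at most $2e^{-\beta\omega/2}\|X\|^2$. For a large constant $\omega$, this is at most half the right side. Hence
$$\langle X^2\rangle\ge\langle XX^g_H(0)\rangle=\sum_{i,j}\frac{p_i+p_j}2e^{-\beta(E_i-E_j)^2}|X_{ij}|^2\ge \tfrac12e^{-(C+\omega^2)\beta}\|X\|^2.$$
Finally expand the first factor $X$ in Paulis, and use $\sum_O|X[O]|\le C\|X\|$. ∎

## 4. KMS tests determine the generator

A bounded periodic entire function is constant. We need a version that assumes only approximate periodicity, on a finite interval.

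**Lemma 5.** Let $c\ge1$ and let $\psi$ be entire. Suppose $|\psi|,|\psi'|,|\psi''|\le e^{c\beta L}$ on $\Sigma$, and $|\psi|\le cL$ on $\mathbb R$. Put $\Delta=\max_{|t|\le3\beta L}|\psi(t-i\beta)-\psi(t)|$. Then
$$|\psi'(0)|\le C_ce^{-L}+e^{C_c\beta L}\Delta .$$

*Proof.* Put $M=e^{c\beta L}$, $\tau=e^{-L}/M$, $\theta=e^{-2L}$ and $z_0=-i\tau$. Define
$$\chi(z)=\exp\big(-\theta\cosh(z/\beta+i/2)\big),\qquad h(z)=\frac{(\pi/\beta)^2}{\sinh^2(\pi(z-z_0)/\beta)}.$$
On $\Sigma$ we have $|\chi(z)|\le\exp(-\theta e^{|\operatorname{Re}z|/\beta}/4)$. The exponential is 1-Lipschitz on the left half-plane, so for real $t$,
$$|\chi(t-i\beta)-\chi(t)|\le\theta|\sinh(t/\beta)|.$$
From $|\sinh(u+iy)|^2=\sinh^2u+\sin^2y$ we obtain
$$\int|h(t)|\,dt\le C/\tau,\qquad\int|\sinh(t/\beta)\,h(t)|\,dt\le C\log(\beta/\tau)\le C_cL^2 .$$

The function $h$ has period $i\beta$. Its only pole in $\Sigma$ has principal part $(z-z_0)^{-2}$. By the residue theorem,
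$$(\chi\psi)'(z_0)=\frac1{2\pi i}\int\Big(\chi(t-i\beta)\big[\psi(t-i\beta)-\psi(t)\big]+\big[\chi(t-i\beta)-\chi(t)\big]\psi(t)\Big)h(t)\,dt .$$
The first summand is at most $\Delta$ in absolute value for $|t|\le3\beta L$, and at most $2M\exp(-e^L/4)$ elsewhere. The second contributes at most $C_c\theta L^3$ to the integral. Since $M\le e^{cL^2}$,
$$|(\chi\psi)'(z_0)|\le C\Delta/\tau+C_ce^{-L}.$$
To finish, note that $|\chi(z_0)|\ge1/e$, $|\chi'(z_0)|\le\theta$, $|\psi(z_0)|\le cL+1$ and $|\psi'(0)-\psi'(z_0)|\le e^{-L}$. ∎

**Lemma 6.** Let $G$ be tame, $U$ any unitary, and $O$ a Pauli on $B_2$. Put
$$\Xi(t)=UA_G^f(t-i\beta)U^\dagger\,O_H(t)-O_H(t)\,UA^f_G(t)U^\dagger .$$
Then
$$\big|\big\langle O\big(U[G,A]U^\dagger-[H,UAU^\dagger]\big)\big\rangle\big|\le Ce^{-L}+e^{C\beta L}\max_{|t|\le3\beta L}|\langle\Xi(t)\rangle| .$$

*Proof.* Let $\psi(z)=\langle O_H(z)\,UA^f_G(z)U^\dagger\rangle$. Differentiation replaces $O$ by $i[H,O]$ or $A$ by $i[G,A]$. So (1) and (4) give the hypotheses of Lemma 5. They also give $\psi(t-i\beta)-\psi(t)=\langle\Xi(t)\rangle$.

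By (6), $\psi'(0)$ is within $Ce^{-L}$ of
$$i\langle[H,O]\,UAU^\dagger\rangle+i\langle O\,U[G,A]U^\dagger\rangle .$$
By the first identity in (1), $\langle[H,O]\,UAU^\dagger\rangle=-\langle O[H,UAU^\dagger]\rangle$. Now apply Lemma 5. ∎

## 5. Local certificates

Let $R\ge6\beta L$ be an integer. A *word* on a set $S$ is a product of at most 10 factors. Each factor is either

- a Pauli on $S$, or
- a unitary $e^{itF}$, where $|t|\le R$ and $F$ is a $k$-local Hamiltonian on $S$ with $|F|\le2$.

A *long word* may have 20 factors. These definitions do not involve $\Gamma$.

The next proposition is the amplification step.

**Proposition 7 (stationarity forces commutation).** There is a constant $C_0$ with the following property. Let $L\ge C_0\beta$, let $V$ be tame, and let $S\supseteq B_{C_0\beta L}$. Suppose $|\langle[V,w]\rangle|\le e^{-C_0\beta L}$ for every word $w$ on $S$. Then every term of $[V,H]$ acting on $x$ has coefficient at most $e^{C_0\beta-L/2}$ in absolute value.

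*Proof.* In this proof $C$ is independent of $C_0$. Use Lemma 6 with $G=H$, $U=e^{i\sigma V}$ and $\sigma=e^{-L/2}$.

Fix $|t|\le3\beta L$ and write $\Xi=\Xi(t)$. The operator $\Xi_V(-\sigma)=U^\dagger\Xi U$ is a KMS test (5) for $H$, so its mean in $\rho$ is zero. Therefore
$$\langle\Xi\rangle=\langle\Xi-\Xi_V(-\sigma)\rangle=i\int_0^\sigma\langle[V,\Xi_V(-r)]\rangle\,dr .$$
By (4), $\Xi_V(-r)$ is an integral over $u$, with weights at most $e^{C\beta L-(u-t)^2}$, of the two operators
$$\big(UA_H(u)U^\dagger O_H(t)\big)_V(-r),\qquad\big(O_H(t)\,UA_H(u)U^\dagger\big)_V(-r).$$
Let $J$ be either one.

If $|u|\le4\beta L$, restricting $H$ and $V$ to $S$ inside $J$ turns it into a word $w$. The truncation principle and Lemma 3(i) give $\|[V,J-w]\|\le e^{(C-C_0)\beta L}$.

If $|u|>4\beta L$, then $|u-t|\ge\beta L$ and $\|[V,J]\|\le e^{C|u|}$.

Combining the two ranges and using the hypothesis,
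$$|\langle\Xi\rangle|\le e^{C\beta L}\big(e^{-C_0\beta L}+e^{-(\beta L)^2/2}\big).$$
Recall that $\beta L\ge C_0$. So for large $C_0$, Lemma 6 gives $|\langle O\,\Phi(\sigma)\rangle|\le Ce^{-L}$, where
$$\Phi(r)=([H,A])_V(r)-[H,A_V(r)].$$

Let $Y=i[V,H]$. We have $\Phi(0)=0$, and $\Phi'(0)=[Y,A]$ by the Jacobi identity. Lemma 3 gives $\|\Phi''\|\le C$ on $[0,1]$. Hence
$$|\langle O[Y,A]\rangle|\le C(e^{-L}/\sigma+\sigma)=2Ce^{-L/2}$$
for every $A$ and every Pauli $O$ on $B_2$. Lemma 4 finishes the proof. ∎

**Proposition 8 (commuting errors are visible).** There is a constant $C_1$ with the following property. Let $G$ be tame, $W=G-H$ and $\nu=|[H,W]|_x+|W|^2$. Every Pauli $Q$ acting on $x$ satisfies
$$|W[Q]|\le e^{C_1\beta}\Big(\nu+\max_{A,O}|\langle Z_G^g(A,O,0)\rangle|\Big),$$
where $O$ ranges over Paulis of weight at most $k$ on $B_1$.

*Proof.* Put $\Lambda(J)=[[H,W],J]-[W,[W,J]]$. If $J'(z)=i[G,J(z)]$ and $F(z)=i[W,J(z)]$, then
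$$J'-i[H,J]=F,\qquad F'-i[H,F]=\Lambda(J).\tag{7}$$
By Lemma 3, $\|\Lambda(A_G(u))\|\le\nu e^{C(1+|u|)}$.

Let $X=i[W,A]$. Integrating the second equation of (7) gives
$$\|i[W,A_G(u)]-X_H(u)\|\le\nu e^{C(1+|u|)}.\tag{8}$$

Let $\psi(z)=\langle O_H(z)A_G^g(z)\rangle$. For any differentiable family $J$, (1) shows that the derivative of $\langle O_H(z)J(z)\rangle$ is $\langle O_H(z)(J'-i[H,J])\rangle$. So (7) gives
$$\psi'(0)=\langle O\,i[W,A_G^g(0)]\rangle,\qquad\psi''(z)=\langle O_H(z)\Lambda(A_G^g(z))\rangle .$$
By (1), (4) and (8), we have $|\psi''|\le e^{C\beta}\nu$ on $\Sigma$, and $|\psi'(0)-\langle OX^g_H(0)\rangle|\le e^{C\beta}\nu$.

Also $\psi(-i\beta)-\psi(0)=\langle Z^g_G(A,O,0)\rangle$. Taylor's theorem now gives
$$\big|\langle Z_G^g(A,O,0)\rangle+i\beta\langle OX_H^g(0)\rangle\big|\le e^{C\beta}\nu .$$
Apply the second inequality of Lemma 4 with $Y=W$. ∎

Define the *defects* of a candidate $G$ at $(x,S)$ by
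$$D_0(G)=\sup|\langle Z_G^f(A,w,t)\rangle|,\qquad D_1(G)=\sup\max\big\{|\langle[G,w]\rangle|,\ |\langle Z_G^g(A,O,0)\rangle|\big\}.$$
The suprema run over $A$, words $w$ on $S$, times $|t|\le3\beta L$, and Paulis $O$ of weight at most $k$ on $S$. Both defects vanish at $G=H$.

**Proposition 9.** Put $\gamma_0=e^{-C_1\beta}/100$. One can fix $L=O(\beta)$, $\eta=e^{-O(\beta^2)}$ and $R_0=O(\beta^2)$ so that the following holds. Let $R\ge R_0$ and $S\supseteq B_R$, let $G$ be tame, and let $Q$ act on $x$.

(a) If $D_0(G)\le\eta$, then $|(G-H)[Q]|\le\gamma_0/2$.

(b) If $0<\gamma\le\gamma_0$, $|G-H|\le2\gamma$ and $D_1(G)\le\eta\gamma$, then $|(G-H)[Q]|\le\gamma/4$.

*Proof.* Let $W=G-H$. We take $\eta\le e^{-C_0\beta L}$ and $R_0\ge(C_0+6)\beta L$.

For (a), use Lemma 6 with $U=I$. Replacing $O_H(t)$ by the word $O_{H^S}(t)$ changes $\Xi(t)$ by at most $e^{C\beta L-R}$. Lemma 4 then gives
$$|W[Q]|\le e^{C\beta}\big(e^{-L}+e^{C\beta L}(\eta+e^{-R})\big).$$

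For (b), the normalized error $V=W/\gamma$ is tame. By (1),
$$|\langle[V,w]\rangle|=|\langle[G,w]\rangle|/\gamma\le\eta .$$
Apply Proposition 7 at every root within distance $L$ of $x$. All coefficients of $[H,V]$ are at most $C$, so $|[H,V]|_x\le e^{C_0\beta-L/2}+Ce^{-L}$. Proposition 8 gives
$$|W[Q]|\le\gamma e^{C_1\beta}\big(\eta+e^{C_0\beta-L/2}+Ce^{-L}\big)+\gamma/25 .$$

Take $L$ to be a large multiple of $\beta$. Then take $R_0$ and $\log(1/\eta)$ to be large multiples of $\beta L$. Both claims follow. ∎

**Proof of Theorem 2.** Let $\Delta$ be the maximum in the theorem, and suppose $\gamma=|G-H|>0$. Let $\Gamma$ be the union of the two graphs. Take $x$ in the support of a Pauli attaining $\gamma$, and take $R=\lceil R_0\rceil$ and $S=B_R$.

Since $|B_r|^p\le e^{p\kappa r}$, we have $|\operatorname{tr}(\rho_H-\rho_G)X|\le\Delta N_{p\kappa}(X)$ for every $X$. Each test operator in $D_0(G)$ and $D_1(G)$ has mean zero in $\rho_G$. By Lemma 3 and (4), its $N_{p\kappa}$-norm is at most $e^{C_p\beta^2}$. So both defects are at most $e^{C_p\beta^2}\Delta$.

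If $\gamma>\gamma_0$, Proposition 9(a) forces $D_0(G)>\eta\ge\eta\gamma/2$. Otherwise Proposition 9(b) forces $D_1(G)>\eta\gamma$. In both cases $\gamma\le2\eta^{-1}e^{C_p\beta^2}\Delta$. ∎

## 6. The decoder

The algorithm runs in stages, each on fresh copies. A stage starts with an accuracy $\gamma$ and an estimate $K\in\mathcal H$ such that
$$|K-H|\le\gamma,\quad\text{and every term of }K\text{ is a term of }H.\tag{9}$$
It produces a new estimate satisfying (9) with accuracy $\gamma'$.

- The first stage has $K=0$, $\gamma=1$ and $\gamma'=\gamma_0$. It uses the defect $D=D_0$.
- Later stages have $\gamma\le\gamma_0$ and $\gamma'=\gamma/2$. They use $D=D_1$.

The parameters $R\ge R_0$ and $\xi>0$ are fixed below. Put $s=\lceil e^{\kappa R}\rceil$.

In parameter learning, the *allowed* Paulis are the listed ones, and the *test sets* are the radius-$R$ balls in the graph of the list. In structure learning, all non-identity Paulis of weight at most $k$ are allowed, and all sets of size at most $s$ are test sets.

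Section 7 shows how to obtain the following estimates for every test set $S$:

- **(E1)** $\langle w\rangle$ and $\langle[P,w]\rangle$ within $\xi$, for all long words $w$ on $S$ and allowed $P$ meeting $S$.
- **(E2)** $\langle[K,w]\rangle$ within $\xi\gamma$, for all words $w$ on $S$.
- **(E3)** $\langle Z_K^g(A,O,0)\rangle$ within $\xi\gamma$, for all roots in $S$, all $A$, and all Paulis $O$ of weight at most $k$ on $S$.

A *correction* is an $E\in\mathcal H$ with allowed terms and coefficients in $[-\gamma,\gamma]\cap\xi\gamma\mathbb Z$. The candidate $G=K+E$ is tame for the union of the graphs of $H$ and $E$, and $|G-H|\le2\gamma$.

Rounding $H-K$ toward zero gives a correction $E^*$. By Lemma 3(iii), (4) and $D(H)=0$,
$$D(K+E^*)\le e^{C\beta^2}s\xi\gamma.\tag{10}$$
Here and in Lemma 10, $C$ is independent of $R$ and $\xi$.

**Lemma 10.** Suppose the test set $S$ contains the radius-$R$ ball about $x$ in the union of the graphs of $K$ and $E$. From $K$, the estimates (E1)–(E3), and the part of $E$ whose terms meet $S$, one can compute a number $\hat D$ with
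$$|\hat D-D(K+E)|\le\gamma e^{C\beta^2}(e^{-R}+s\xi).$$

*Proof.* Put $G=K+E$, and apply the truncation principle in that union graph.

For $D_0$, cut the filter integrals at $|u|=R$ and replace $G$ by $G^S$. By (4), the error is at most $e^{C\beta^2-R}$. What remains is an integral of long words with total weight at most $e^{C\beta^2}$. Use (E1), and recall that $\gamma=1$ in this stage.

For $D_1$, first write
$$\langle[G,w]\rangle=\langle[K,w]\rangle+\sum_PE[P]\,\langle[P,w]\rangle.$$
The sum has at most $ds$ nonzero terms, and $|E|\le\gamma$. Use (E1) and (E2).

Next, (E3) gives $\langle Z_K^g\rangle$, so it remains to estimate $\langle Z_G^g-Z_K^g\rangle$. By (3),
$$A_G(u)-A_K(u)=i\gamma\int_0^u\big([E/\gamma,A_K(r)]\big)_G(u-r)\,dr .$$
Cut the filter integrals at $|u|=R$, and restrict the tame Hamiltonians $G$, $K$ and $E/\gamma$ to $S$. The error is at most $\gamma e^{C\beta-R}$. Expanding $E^S$ in Paulis leaves an integral of words with total weight at most $\gamma se^{C\beta}$. Use (E1).

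The suprema and integrals can be discretized with a mesh independent of $n$ and $\gamma$. For the commutator test this follows from $\langle[G,w]\rangle=\langle[G-H,w]\rangle$. ∎

Now fix $R=O(\beta^2)$, and then $\xi=e^{-O(\beta^2)}$, so that the bounds in (10) and Lemma 10 are at most $\eta\gamma/4$. Say that $E$ *passes* at $(x,S)$ if $\hat D\le\eta\gamma/2$. We obtain two properties.

- **Completeness.** $E^*$ passes whenever Lemma 10 applies to it.
- **Soundness.** Suppose $E$ passes, and $S$ contains the radius-$R$ ball about $x$ in the union of the graphs of $H$ and $E$. By Proposition 9, $|(K+E-H)[Q]|\le\gamma'/2$ for every Pauli $Q$ acting on $x$.

**Known list.** For each $x$, let $S$ be its radius-$R$ ball in the graph of the list. Enumerate the at most $(3/\xi)^{ds}$ choices of coefficients for listed Paulis meeting $S$, and take one that passes. It exists by completeness. It is accurate at $x$ by soundness.

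**Unknown graph.** Soundness now refers to a ball that we do not know. We handle this with a finite game, played on the classical data. The *row* of $E$ at a qubit lists the terms acting there, with their coefficients.

1. Challenger names at most $s$ qubits, one at a time, starting with $x$.
2. Responder answers each with a row. His answers so far must always be rows of a single correction.
3. Challenger may stop whenever the named set $S$ contains the radius-$R$ ball about $x$ in the graph formed by $K$ and the revealed terms.
4. She wins if she stops and the sum of the revealed terms fails at $(x,S)$. Otherwise Responder wins.

Responder wins by giving the rows of $E^*$. Indeed, all terms of $E^*$ meeting $S$ are then revealed. So the ball condition in step 3 also holds for $E^*$, the value $\hat D$ is that of $E^*$, and completeness applies.

Conversely, take any winning strategy for Responder. Consider a Challenger who knows $H$. She runs breadth-first search to depth $R$ in the graph formed by $H$ and the revealed terms. Later answers cannot add an edge at a qubit already named. So she names exactly the radius-$R$ ball in the final graph, which has at most $s$ vertices. By (9) she may then stop. Soundness shows that Responder's first row was accurate.

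The game tree has size $(n/\xi)^{O(s)}$. The decoder evaluates it and takes a winning first row. This requires no knowledge of $H$.

**Finishing a stage.** Estimate each coefficient of $H$ by that of $K+E$, using the correction found at the first qubit of its support. Every error is at most $\gamma'/2$. Set estimates of magnitude at most $\gamma'/2$ to zero, and clip the rest to $[-1,1]$. This restores (9) with accuracy $\gamma'$.

## 7. The measurements

Let $\delta'$ be the failure probability allowed in a stage. Recall that $s$ and $1/\xi$ are at most $e^{C\beta^2}$.

### 7.1 Estimates (E1) and (E2)

**For Theorem 1(b).** Measure every qubit in an independent random Pauli basis. This gives an unbiased estimator, bounded by $3^\ell$, for the mean of every Pauli of weight $\ell$ [HKP].

The operators in (E1) and (E2) are combinations of Paulis of weight at most $s+k$, whose coefficients have absolute sum $2^{O(s)}$. By Hoeffding's inequality and a union bound, $2^{O(s)}(\xi\gamma)^{-2}\log(n/\delta')$ copies suffice.

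**Nets.** Put $\zeta=\xi/(Cs^2)$ with $C$ large. The words, and the long words, on a test set have $\zeta$-nets in operator norm of logarithmic size $O(s^k\log(sR/\zeta))\le e^{C\beta^2}$. By (1),
$$\langle[K,w]\rangle=\sum_P(K-H)[P]\,\langle[P,w]\rangle.\tag{11}$$
So moving $w$ by $\zeta$ changes this quantity by at most $2ds\gamma\zeta$. It therefore suffices to treat net elements.

**For Theorem 1(c).** We use dimension-free shadow tomography [JHL, GPSTW]: the means of $m$ observables of norm at most 1 can be estimated within $\alpha$, with probability $1-\delta'$, from $O(\alpha^{-2}\log m\log(m/\delta'))$ copies.

Apply it to the normalized Hermitian and anti-Hermitian parts of the required operators, over all test sets. Here $\log m\le e^{C\beta^2}\log n$ and $\alpha=\zeta\gamma$. The cost is $e^{C\beta^2}\gamma^{-2}\log n\log(n/\delta')$.

**For Theorem 1(a).** We need only Aaronson's theorem [Aa]: the means of $m$ observables of norm at most 1 on $\ell$ qubits can be estimated within $\zeta$, with probability $0.9$, from $\operatorname{poly}(\ell,\log m,1/\zeta)$ copies.

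Split the balls $B_{R+1}(x)$ into $e^{C\beta^2}$ classes of pairwise disjoint balls. Treat each class in parallel, and take medians of $O(\log(n/\delta'))$ runs. This gives (E1) on the net, with accuracy $\zeta$, from $e^{C\beta^2}\log(n/\delta')$ copies.

For (E2) we use a barycentric spanner [AK]. Let $q\le ds$ be the number of listed Paulis meeting $S$. For a net word $w$, let $\hat v_w\in\mathbb C^q$ be our estimate of the vector $(\langle[P,w]\rangle)_P$.

Among these vectors, choose a basis $\hat v_{w_1},\dots,\hat v_{w_l}$ of their span with maximum volume. By Cramer's rule, each $\hat v_w$ equals $\sum_jc_j\hat v_{w_j}$ with $|c_j|\le1$. Then (11) gives
$$\Big|\langle[K,w]\rangle-\sum_jc_j\langle[K,w_j]\rangle\Big|\le q(q+1)\zeta\gamma .$$
So it suffices to measure the $l\le q$ operators $[K,w_j]$ directly, to accuracy $\zeta\gamma$. Done in parallel over each class, this costs $e^{C\beta^2}\gamma^{-2}\log(n/\delta')$ copies.

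### 7.2 Estimate (E3)

Truncating at one radius that grows with $1/\gamma$ would spoil the rate. We choose the radius at random instead. Balls are now taken in the graph of $K$, which is known.

Since $\langle A_K^g(-i\beta)O\rangle$ is the complex conjugate of $\langle OA^g_K(i\beta)\rangle$, it suffices to estimate $\langle OJ_x\rangle$ for $J_x=A^g_K(z)$ with $z\in\{0,i\beta\}$. We treat the six choices of $z$ and the Pauli type of $A$ separately.

Write $J_x=\sum_{r\ge0}J_{x,r}$, where the partial sum up to $r$ is $A^g_{K^{B_r}}(z)$. Then $J_{x,r}$ is supported in $B_r(x)$. By (2) and (4), for every $a\ge0$,
$$\|J_{x,r}\|\le e^{C_a\beta-ar}.\tag{12}$$
Let $b_r$ be twice this bound for $a=2\kappa+1$. Let $\mathcal U_{x,r}$ be a unitary on $B_r(x)$ and private ancillas whose ancilla-zero block is $J_{x,r}/b_r$. On each copy of $\rho$:

1. Choose $r\ge0$ with probability $2^{-r-1}$.
2. Activate each qubit independently with probability $p_r=e^{-2\kappa r}/(2k+2)$.
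3. For each active $x$, in any order, apply $\mathcal U_{x,r}$ controlled on a fresh qubit in state $|+\rangle$.
4. Measure all system and control qubits in random Pauli bases.

Call $(x,O)$ *clean* if $x$ is active and the radius-$r$ ball of no other active qubit meets $B_r(x)\cup\operatorname{supp}O$. At most $(k+1)e^{2\kappa r}$ qubits can conflict. So, given $r$, this event has a known probability $\pi\ge p_r/2$.

On this event the other circuits act on disjoint qubits. The mean of $(\sigma^X+i\sigma^Y)\otimes O$, with the first factor on the control of $x$, is therefore $\langle OJ_{x,r}\rangle/b_r$.

Multiply the random-Pauli estimator of this mean by $2^{r+1}b_r/\pi$ if $(x,O)$ is clean, and by zero otherwise. The result is an unbiased estimator of $\langle OJ_x\rangle$. It is bounded by
$$C\sup_r2^re^{2\kappa r}b_r\le e^{C\beta}.$$
By Hoeffding's inequality and a union bound over $O(n^{k+1})$ pairs, (E3) costs $e^{C\beta^2}\gamma^{-2}\log(n/\delta')$ copies.

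**Gate count.** Fix $\beta$. Since (12) holds for every $a$, we may discard all radii beyond some $r_*=o(\log(1/\varepsilon))$, with bias at most $\xi\gamma/10$.

By Poisson summation, Riemann sums with $e^{O(r)}\operatorname{polylog}(1/\varepsilon)$ nodes approximate the Gaussian integrals in $J_{x,r}$ to the accuracy needed. Hamiltonian simulation and a linear combination of unitaries then give a block-encoding of $J_{x,r}$.

Singular value amplification [GSLW] multiplies an encoded block by $\lambda>1$, provided the result has norm at most $1/2$. It achieves error $\alpha$ with $O(\lambda\log(\lambda/\alpha))$ uses of the encoding. Hence a sufficiently accurate $\mathcal U_{x,r}$ costs $e^{O(r)}\operatorname{polylog}(1/\varepsilon)=\varepsilon^{-o(1)}$ gates. A clean estimate involves only one such circuit, so these errors do not accumulate with $n$.

### 7.3 Proof of Theorem 1

Run stages until the accuracy is at most $\varepsilon$. Number them $j=0,1,\dots$ backward from the last. Stage $j$ has $\gamma\ge2^j\varepsilon$. Give it failure probability $2^{-j-1}\delta$. Then
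$$\sum_{j\ge0}(2^j\varepsilon)^{-2}\log(2^{j+1}n/\delta)=O\big(\varepsilon^{-2}\log(n/\delta)\big).$$
Together with Sections 7.1 and 7.2, this gives the three sample bounds. The claim about the terms of $\hat H$ is part of (9).

For fixed $\beta$, the nets, local searches and local measurement circuits of Sections 6 and 7.1 have size independent of $n$ and at most polylogarithmic in $1/\varepsilon$ in case (a). The circuits of Section 7.2 cost $n\varepsilon^{-o(1)}$ gates per copy. This gives the running time in (a).

In case (b) there are $n^{O(s)}$ test sets, and the $n$ game trees each have size $(n/\xi)^{O(s)}$. Since $s$ and $\xi$ depend only on $\beta$, $k$ and $d$, the running time is polynomial. ∎
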